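\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\theoremstyle{definition}
\newtheorem{rems}[equation]{Remarks}
\renewcommand{\labelenumi}{\arabic{enumi})}

\def\Z{\mathbb Z}
\def\ve{\varepsilon}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\Conf}{\operatorname{Conf}}

\begin{document}

\title{Eigenvalues of surfaces beyond the analytic systole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the bound of Ballmann, Matthiesen, and Mondal on the number of small eigenvalues to the whole spectrum. If a Riemannian surface $S$ of finite type with $\chi(S)<0$ contains no $k+1$ disjoint discs, annuli, or cross caps with first Dirichlet eigenvalue below $\lambda$, then it has at most $2\lfloor3k/2\rfloor-\chi(S)$ eigenvalues below $\lambda$. This is optimal for every $k$.
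\end{abstract}

\maketitle

\section{Introduction}

Buser \cite{Bu} found hyperbolic metrics on the closed surface of genus $g\ge2$ with $2g-2$ eigenvalues as close to zero as one wishes. Otal and Rosas \cite{OR} proved that no such metric has more than $2g-2$ eigenvalues in $[0,1/4]$. Their argument is topological and goes back to work of S\'evennec \cite{Se} and Otal \cite{Ot} on multiplicities.

Ballmann, Matthiesen, and Mondal \cite{BMM1,BMM} extended this to arbitrary metrics. In place of $1/4$ they use the \emph{analytic systole} $\Lambda(S)$, the infimum of the first Dirichlet eigenvalues of the discs, annuli, and cross caps in $S$. By \cite[Theorem 1.5]{BMM}, a complete surface $S$ of finite type with $\chi(S)<0$ has at most $-\chi(S)$ eigenvalues $\le\Lambda(S)$. Since then, $\Lambda(S)$ has been estimated geometrically \cite{BMM2}, one eigenvalue has been saved for hyperbolic surfaces of large systole \cite{Ja}, and the bound has been carried over to pseudo-Laplacians \cite{BMP}. The bound says nothing about levels above $\Lambda(S)$. In this article we treat all levels.

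Let $S$ be a connected surface of \emph{finite type}, that is, with finite Euler characteristic and compact, possibly empty, boundary. We endow $S$ with a Riemannian metric, which need not be complete. We also allow a smooth potential $V$ which is bounded from below, although $V=0$ is the case of main interest. For an open subset $\Omega$ of the interior of $S$, put
\[
 \lambda_0(\Omega)=\inf_{0\ne f\in C_c^\infty(\Omega)}R(f),
 \qquad R(f)=\frac{\int|\nabla f|^2+Vf^2}{\int f^2}.
\]
By the spectrum of $S$ we mean that of the Friedrichs extension of $\Delta+V$, so that the boundary condition is Dirichlet's. Eigenvalues are counted with multiplicity and numbered $\lambda_0\le\lambda_1\le\cdots$.

Call $\Omega$ \emph{elementary} if it is diffeomorphic to an open disc, annulus, or cross cap (M\"obius band). For $k\ge0$, define
\begin{equation}
 \Lambda_k(S)=\inf\max\{\lambda_0(\Omega_0),\dots,\lambda_0(\Omega_k)\},
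\end{equation}
where the infimum runs over all families of $k+1$ pairwise disjoint elementary domains. Thus $\Lambda_0(S)=\Lambda(S)$.

\begin{thm}\label{main}
Let $S$ be a Riemannian surface of finite type with $\chi(S)<0$. For every $k\ge0$, the number of eigenvalues of $S$ which are $<\Lambda_k(S)$ is at most
\[
 2\lfloor3k/2\rfloor-\chi(S)=
 \begin{cases}3k-\chi(S)&\text{if $k$ is even},\\
 3k-1-\chi(S)&\text{if $k$ is odd}.\end{cases}
\]
\end{thm}

The bound cannot be lowered for any $k$, not even for the Laplacian.

\begin{thm}\label{sharp}
Let $S$ be closed and orientable of genus $g\ge2$, let $k\ge0$, and let $V=0$. Then $S$ carries a Riemannian metric with at least
\[
 \lfloor5k/2\rfloor+\min\{g,\lfloor k/2\rfloor\}-\chi(S)
\]
eigenvalues $<\Lambda_k(S)$. In particular, the bound in Theorem \ref{main} is attained whenever $k\le2g+1$.
\end{thm}

We obtain Theorem \ref{main} from a finer count. Let $N(\lambda)$ be the dimension of the spectral subspace of $(-\infty,\lambda)$. Let $m(\lambda)$ be the largest number of pairwise disjoint elementary domains $\Omega$ with $\lambda_0(\Omega)<\lambda$, and let $d(\lambda)\le m(\lambda)$ be the corresponding number for discs alone. These numbers may be infinite.

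\begin{thm}\label{count}
For $S$ as in Theorem \ref{main} and every real $\lambda$,
\[
 m(\lambda)\le N(\lambda)\le m(\lambda)+2d(\lambda)-\chi(S).
\]
If $m(\lambda)=d(\lambda)$ and this number is odd, the second inequality is strict.
\end{thm}

The first inequality is just the min-max principle. The second gives $N\le3m-2-\chi(S)$ if $d<m$, and hence $N\le2\lfloor3m/2\rfloor-\chi(S)$ in all cases. Since $m(\Lambda_k(S))\le k$, Theorem \ref{main} follows.

On a closed surface with $\chi(S)<0$, the multiplicity of $\lambda_j$ is at most $2j+3-2\chi(S)$, by Nadirashvili \cite{Na}. For $j=1$, S\'evennec \cite{Se} lowered this to $5-\chi(S)$. Theorem \ref{main} contains his bound and extends it to all $j$.

\begin{cor}\label{mult}
If $S$ is closed with $\chi(S)<0$, then the multiplicity of $\lambda_j$ is at most $2j+3-\chi(S)$ for odd $j$ and at most $2j+2-\chi(S)$ for even $j$.
\end{cor}

Indeed, the asserted bound increases with $j$, so we may assume that exactly $j$ eigenvalues are smaller than $\lambda_j$. We have $\lambda_j<\Lambda_{j+1}(S)$ by Lemma \ref{courant} below. Hence $j$ plus the multiplicity of $\lambda_j$ is at most $2\lfloor3(j+1)/2\rfloor-\chi(S)$, which is the claim. We do not assert that the corollary is sharp for $j\ge2$. For the sphere and for plane domains, sharp multiplicity bounds were found recently in \cite{CLZ}.

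\begin{rems}
1) For $k=0$ and complete metrics, \cite{BMM} also covers the endpoint $\Lambda_0(S)$. The endpoint cannot be included for general $k$. On the Klein quartic, $\lambda_1$ has multiplicity $8$ \cite{FP}. As $\Lambda_1\ge\lambda_1$, there are at least $9$ eigenvalues $\le\Lambda_1$, whereas $2-\chi=6$.

2) For compact $S$, let $\mathfrak L_{k+1}$ be the energy of a spectral minimal partition into $k+1$ domains \cite{HHT}. Then
\[
 \lambda_k\le\mathfrak L_{k+1}\le\Lambda_k(S)\le\lambda_{2\lfloor3k/2\rfloor-\chi(S)},
\]
so that Theorem \ref{main} is a converse to the inequality behind Courant's nodal domain theorem. Converses of this kind are known for graphs of bounded genus \cite{LOT}, but they lose a constant factor in the eigenvalue. Here only the index changes.

3) If $d(\lambda)=0$, then $0\le N(\lambda)-m(\lambda)\le-\chi(S)$. For a closed hyperbolic surface and $V=0$, the Faber--Krahn inequality shows that this applies up to the first Dirichlet eigenvalue of the hyperbolic disc of the same area. That number exceeds $1/4$ by an amount which depends only on the genus.

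4) Deleting finitely many points does not change $N$ and does not increase $m$ or $d$. Hence Theorems \ref{main} and \ref{count} hold for $\chi(S)\ge0$ with $1$ in place of $-\chi(S)$.

5) For fixed genus $g$ and $k>2g+1$, we do not know the exact maximal number of eigenvalues below $\Lambda_k$. By Theorems \ref{main} and \ref{sharp}, its growth rate in $k$ lies between $5/2$ and $3$.
\end{rems}

The frame of our proof is S\'evennec's Borsuk--Ulam argument. As in \cite{OR}, we sort functions by the Euler characteristic of their nodal domains, and as in \cite{BMM1,BMM}, we use approximate nodal domains and fill in discs. This accounts for the term $-\chi(S)$.

Above the analytic systole, there are also functions all of whose relevant nodal domains are elementary. These domains can be born, merge, engulf one another, and move around. We show that the first three kinds of events occur at most $m+d$ times in succession, and that the motion is governed by a braid group on at most $d$ strands. A separate Borsuk--Ulam estimate for each stage would give a quadratic bound. We get a linear one by treating all stages at once, with a vanishing lemma in the spirit of Gromov's theorem on amenable covers \cite{Gr}. The gain for odd $k$ comes from a count of signs, as in combinatorial proofs of Kneser's conjecture \cite{Ma}.

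\section{Prerequisites from topology}

Our test functions are supported in the interior of $S$, so we replace $S$ by its interior from now on. We assume $\chi(S)<0$. Subsurfaces are compact with smooth boundary, and cohomology has coefficients in $\Z_2$.

Every contractible embedded circle in $S$ bounds a unique disc. Let $C$ be a connected subsurface. A \emph{hole} of $C$ is a closed disc which is bounded by a boundary circle of $C$ and does not contain $C$. We write $\hat C$ for the union of $C$ with its holes. A connected subsurface is \emph{essential} if its fundamental group is non-trivial and injects into $\pi_1(S)$.

\begin{lem}\label{fill}
Let $C$ and $C'$ be connected subsurfaces.
\begin{enumerate}
\item $\hat C$ is a disc or is essential.
\item If $C\subseteq\Int C'$, then $\hat C\subseteq\Int\hat C'$.
\item If $C\cap C'=\emptyset$, then $\hat C\cap\hat C'=\emptyset$, unless one of $\hat C,\hat C'$ lies in the interior of a hole of $C'$ or $C$, respectively.
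\end{enumerate}
\end{lem}

\begin{proof}
If a boundary circle of $C$ bounds a disc containing $C$, then $\hat C$ is this disc. Otherwise no boundary circle of $\hat C$ is contractible, and $\hat C$ is essential. By 1), a circle in $\Int\hat C'$ which is contractible in $S$ bounds a disc in $\Int\hat C'$, and 2) follows. In 3), if $C'$ meets $\hat C$, then $C'$, and with it $\hat C'$, lies in the interior of a hole of $C$. The same holds with the roles exchanged. In the remaining case, the connected set $\hat C'$ misses $\partial\hat C\subseteq C$ and is not contained in $\hat C$, so it misses $\hat C$.
\end{proof}

Fix an auxiliary complete hyperbolic metric without cusps, $S=\Gamma\backslash\mathbb H^2$. We use it to describe essential subsurfaces $F$ by the following standard facts.

If $\chi(F)<0$, let $F^*\subseteq S$ be the projection of the interior of the convex hull of the limit set of a lift of $F$. This is the interior of the geodesically bounded representative of $F$. It lies in the convex core of $S$ and has area $-2\pi\chi(F)$. The assignment $F\mapsto F^*$ preserves inclusions and disjointness.

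If $\chi(F)=0$, then $F$ is an annulus or a cross cap. We call the components of its preimage in $\mathbb H^2$ \emph{strips}. Each strip lies at bounded distance from a unique geodesic, its \emph{axis}, whose stabilizer in $\Gamma$ is infinite cyclic. Only finitely many strips over $F$ have a given axis. Once an axis is oriented, disjoint strips with this axis are linearly ordered from left to right.

Let $\Conf_j(S)$ be the space of $j$-element subsets of $S$ and $\Conf(S)$ the disjoint union of these spaces for $j\ge0$. We write $\cd$ for cohomological dimension.

\begin{lem}\label{braid}
Any subgroup $G$ of $\pi_1(\Conf_j(S))$ satisfies $\cd G\le j+1$. We have $\cd G\le j$ if $j=0$, or if the first strands of the pure braids in $G$ represent elements of one cyclic subgroup of $\pi_1(S)$.
\end{lem}

\begin{proof}
Let $j\ge1$. By the fibrations of Fadell and Neuwirth \cite{FN}, $\Conf_j(S)$ is an aspherical manifold, and the first strand defines a homomorphism from the pure braid group to $\pi_1(S)$ whose kernel is an iterated extension of $j-1$ free groups. Hence the group $G_0$ of pure braids in $G$ has $\cd G_0\le j-1+\cd H$, where $H$ is its image in $\pi_1(S)$. Here $\cd H\le2$, and $\cd H\le1$ if $H$ is cyclic. Finally, $G$ is torsion-free and $G_0$ has finite index, so $\cd G=\cd G_0$ by Serre's theorem \cite[VIII.3.1]{Br}.
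\end{proof}

The next lemma is a form of the usual dimension estimate for complexes of groups.

\begin{lem}\label{vanish}
Let $w\in H^1(M)$ be the class of a twofold covering of a finite polyhedron $M$, let $(U_i)$ be a finite open cover of $M$, and let $n\ge1$. For each non-empty set $I$ of indices, let $p_I$ be a continuous map from $U_I=\bigcap_{i\in I}U_i$ to some space. Call a loop $\gamma$ in $U_I$ \emph{$I$-trivial} if $p_I\circ\gamma$ is null-homotopic. Assume that
\begin{enumerate}
\item $I$-trivial loops are $J$-trivial whenever $\emptyset\ne J\subseteq I$;
\item $w$ vanishes on $\{i\}$-trivial loops, for all $i$;
\item $\cd\,(p_I)_*\pi_1(U_I,x)\le n-|I|$ for all $I$ and all $x\in U_I$.
\end{enumerate}
Then $w^n=0$.
\end{lem}

\begin{proof}
Let $\mathcal G_I$ be the groupoid whose objects are the points of $U_I$ and whose morphisms are paths in $U_I$, two paths with the same ends being identified if they form an $I$-trivial loop. Its vertex groups are the groups in 3). By 1), there are compatible functors $\mathcal G_I\to\mathcal G_J$ for $J\subseteq I$. Form the \v Cech double complexes
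\[
 A^{p,q}=\bigoplus_{|I|=p+1}C^q(N\mathcal G_I),\qquad
 B^{p,q}=\bigoplus_{|I|=p+1}C^q_{\rm sing}(U_I),
\]
where $N$ denotes the nerve. Sending a singular simplex to the string of its consecutive edges defines a morphism $A\to B$. By Mayer--Vietoris, the total cohomology of $B$ is $H^*(M)$. By 3), the vertical cohomology of $A$ vanishes in all bidegrees with $p+q=n$. Hence the total cohomology of $A$ vanishes in degree $n$.

Choose one preimage of each point of $M$ in the twofold covering. For a path $\gamma$, let $\omega(\gamma)\in\Z_2$ be zero exactly if a lift of $\gamma$ joins the chosen preimages of its ends. This is a singular cocycle representing $w$. By 1) and 2), it defines compatible functors $\mathcal G_I\to\Z_2$. Therefore the cochains $(\gamma_1,\dots,\gamma_n)\mapsto\omega(\gamma_1)\cdots\omega(\gamma_n)$ on the $N\mathcal G_{\{i\}}$ form a total cocycle in $A^{0,n}$. It is a coboundary, and its image in $B$ represents $w^n$.
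\end{proof}

\section{Prerequisites from analysis}

Given $\lambda$, we call an open set $\Omega$ \emph{low} if $\lambda_0(\Omega)<\lambda$, and a subsurface low if its interior is. A set containing a low set is low, and a low set has a low component. Recall that $N(\lambda)$ is the supremum of the dimensions of the subspaces $E\subseteq C_c^\infty(S)$ with $R<\lambda$ on $E\setminus\{0\}$.

The following lemma is all that the proof of Theorem \ref{count} needs from analysis. We write $\sigma<\tau$ if $\sigma$ is a proper face of $\tau$.

\begin{lem}\label{family}
Let $1\le n\le N(\lambda)$ be an integer. Then there are an antipodally symmetric triangulation of the $(n-1)$-sphere and, for each of its simplices $\sigma$, disjoint subsurfaces $X_\sigma^+$ and $X_\sigma^-$ of $S$ such that
\begin{enumerate}
\item $X_{-\sigma}^\pm=X_\sigma^\mp$;
\item $X_\sigma=X_\sigma^+\cup X_\sigma^-$ is not empty, and all its components are low;
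\item $X_\sigma^\pm\subseteq\Int X_\tau^\pm$ if $\sigma<\tau$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $E$ as above of dimension $n$, and let $\mathbb S$ be its unit sphere. For $f\in\mathbb S$, the Lipschitz function $\max\{|f|-2\ve,0\}$ has compact support in $\{|f|>\ve\}$ and tends to $|f|$ in $H^1$ as $\ve\to0$. Hence $\{|f|>\ve\}$ is low for small $\ve>0$. Then $\{|f'|>\ve/2\}$ is low for all $f'$ near $f$. By compactness, one $\ve$ serves for all $f\in\mathbb S$.

Put $\eta=\ve/2n$, and triangulate $\mathbb S$ symmetrically so that all simplices have diameter $<\eta$ in the supremum norm. For a simplex $\sigma$ of dimension $r$, choose $f_\sigma\in\sigma$ and a regular value
\[
 t_\sigma\in\big(\ve-(2r+1)\eta,\ \ve-2r\eta\big)
\]
of $|f_\sigma|$, with $f_{-\sigma}=-f_\sigma$ and $t_{-\sigma}=t_\sigma$. Let $X_\sigma^\pm$ be the union of the low components of $\{\pm f_\sigma\ge t_\sigma\}$. Then 1) is clear, 2) holds since $0<t_\sigma<\ve$, and 3) holds since $t_\sigma-t_\tau>\eta$ for $\sigma<\tau$.
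\end{proof}

Next we recall Courant's argument, in the form used for Corollary \ref{mult} and Theorem \ref{sharp}.

\begin{lem}\label{courant}
Let $M$ be a closed connected Riemannian surface, and let $u_0,\dots,u_{j+1}\in H^1(M)$ be non-zero with $u_iu_l=0$ almost everywhere for $i\ne l$. Then $\max R(u_i)>\lambda_j(M)$. In particular, $\Lambda_{j+1}(M)>\lambda_j(M)$.
\end{lem}

\begin{proof}
Suppose that all $R(u_i)\le\lambda_j$. As $\nabla u_i=0$ almost everywhere on $\{u_i=0\}$, we have $R\le\lambda_j$ on the span of $u_0,\dots,u_j$. Some $u\ne0$ in this span is orthogonal to the first $j$ eigenfunctions and is therefore a $\lambda_j$-eigenfunction. It vanishes on $\{u_{j+1}\ne0\}$, a set of positive measure. This is impossible, since nodal sets are finite graphs \cite{Ch}. For the last claim, take a minimizing sequence for $\Lambda_{j+1}(M)$ with normalized test functions, and pass to limits, weakly in $H^1$ and strongly in $L^2$.
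\end{proof}

We now construct the extremal metrics. As in Buser's examples, they consist of blocks joined by thin necks.

\begin{proof}[Proof of Theorem \ref{sharp}]
Write $k=2t+2s+e$ with $t=\min\{g,\lfloor k/2\rfloor\}$ and $e\in\{0,1\}$. Cut $S$ along non-contractible circles into $t$ one-holed tori and $-\chi(S)-t$ pairs of pants. Replace one of the circles by an annulus made of a row of $s+e$ further pairs of pants, the third boundary circle of each being capped by a disc. This divides $S$ into \emph{blocks}: $t$ one-holed tori, $s+e$ discs, and $s+e-t-\chi(S)$ pairs of pants.

For a large integer $n$, assign a closed model surface to each block:
\begin{enumerate}
\item to each torus, the equilateral flat torus with $\lambda_1=1$, which has seven eigenvalues $\le1$;
\item to $s$ of the discs, the round sphere with $\lambda_1=1$, which has four eigenvalues $\le1$;
\item to all other blocks, the round sphere of radius $1/n$, which has one eigenvalue $\le1$.
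\end{enumerate}
From the models, remove geodesic discs of circumference $\ve_n\le1/n^2$ about fixed points, one for each boundary circle of the block, and glue. This gives a piecewise smooth metric on $S$. Points have capacity zero. Hence, for sufficiently small $\ve_n$, the Dirichlet eigenfunctions of the blocks show that
\[
 N(1+1/n)\ge7t+4s+e+(s+e-t-\chi(S))=\lfloor5k/2\rfloor+t-\chi(S).
\]
We claim that $m(1+3/n)\le k$ for large $n$. Then a smooth metric which is sufficiently close in the bi-Lipschitz sense satisfies the same lower bound for $N(1+2/n)$ and has $\Lambda_k\ge1+2/n$, as required.

Suppose that, for infinitely many $n$, there are disjoint elementary domains $\Omega_0,\dots,\Omega_k$ and $u_i\in C_c^\infty(\Omega_i)$ with $R(u_i)<1+3/n$. For each $i$, the restriction of $u_i$ to some block $B_i$ is non-zero and has Rayleigh quotient $<1+3/n$. Passing to a subsequence, we may assume that $B_i$ does not depend on $n$.

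Rescale the small spheres to radius one, normalize $u_i$ in $L^2(B_i)$, and extend it harmonically over the removed discs. This extension is bounded in $H^1$, uniformly in the radii of the discs; compare \cite{RT}. A subsequence converges, weakly in $H^1$ and strongly in $L^2$, to a function $v_i$ of norm one on the model. On the models 1) and 2) we have $R(v_i)\le1$. On the models 3), the energy of $u_i|_{B_i}$ tends to zero and $v_i$ is constant. Moreover, $v_iv_l=0$ if $i\ne l$ and $B_i=B_l$. By Lemma \ref{courant}, a block with model 1) or 2) occurs at most twice among the $B_i$. Any other block occurs at most once.

Suppose that $B_i$ is a pair of pants, and fix a theta graph which is a spine of the thrice punctured sphere. Near this graph, $u_i$ tends to a non-zero constant in $H^1$. By Fubini's theorem, applied to small rotations of the graph, $u_i$ has no zero on one of the rotated graphs once $n$ is large. So $\Omega_i$ contains a spine of $B_i$. Since $\pi_1(\Omega_i)$ is cyclic, $B_i$ is not essential and hence belongs to the row. The spine still contains a loop which is not contractible in $S$. As $\pi_1(S)$ is torsion-free, $\pi_1(\Omega_i)$ injects into it. The circle of the spine around the capped boundary of $B_i$ therefore bounds a disc in $\Omega_i$. Thus $\Omega_i$ contains the whole disc block attached to $B_i$, and no other $\Omega_l$ meets this block. We charge $i$ to this disc block instead of $B_i$.

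Now all indices are charged to tori and discs, and we obtain the contradiction $k+1\le2t+2s+e=k$.
\end{proof}

\section{Proof of Theorem \ref{count}}

Fix $\lambda$ and write $m=m(\lambda)$ and $d=d(\lambda)$. We may assume $m<\infty$. Let $1\le n\le N(\lambda)$, and let $\mathcal P$ be the set of simplices of the triangulation in Lemma \ref{family}, ordered by inclusion. Our task is to bound $n$.

For a symmetric subset $\mathcal Q=-\mathcal Q$ of $\mathcal P$, let $|\mathcal Q|$ be the simplicial complex whose simplices are the chains in $\mathcal Q$. Let $w$ be the class of the covering $|\mathcal Q|\to|\mathcal Q|/\pm$, and let $\ind\mathcal Q$ be the least integer $r\ge0$ with $w^r=0$. Since $|\mathcal P|/\pm$ is a projective space, $\ind\mathcal P=n$. For a partition into symmetric subsets, we have
\begin{equation}\label{subadd}
 \ind(\mathcal Q_1\cup\mathcal Q_2)\le\ind\mathcal Q_1+\ind\mathcal Q_2.
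\end{equation}
This follows from the relative cup product, because the open star of $|\mathcal Q_i|$ deformation retracts equivariantly onto $|\mathcal Q_i|$; compare \cite[Lemma 8]{Se}. Furthermore, $\ind\mathcal Q\le1$ if $\mathcal Q$ admits an odd map to the non-zero elements of a real vector space which takes the same value on comparable elements. Indeed, the covering is then trivial.

Let $F_\sigma=F_{-\sigma}$ be the union of the $\hat C$, where $C$ runs over the components of $X_\sigma$. We call the components of $F_\sigma$ \emph{pieces}. By Lemma \ref{fill}, they are the $\hat C$ for which $C$ does not lie in a hole of another component. Each piece is low, and it is a disc or essential. We give $\hat C$ the sign $\pm$ if $C\subseteq X_\sigma^\pm$. Passing from $\sigma$ to $-\sigma$ reverses all signs.

If $\sigma<\tau$, then $F_\sigma\subseteq\Int F_\tau$. Moreover,
\begin{equation}\label{esssign}
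 \text{an essential piece of $F_\sigma$ lies in an essential piece of $F_\tau$ of the same sign.}
\end{equation}
To see this, let $\hat C$ be the piece and $C'$ the component of $X_\tau$ containing $C$. Then $\hat C'\supseteq\hat C$ is not contained in a disc, so it is a piece. In contrast, a disc may be engulfed by a piece of the opposite sign.

For $l\ge1$, let $\mathcal H_l$ be the set of $\sigma$ for which the pieces of negative Euler characteristic have total Euler characteristic $-l$. Comparing areas with the convex core of $S$, we see that $\mathcal H_l=\emptyset$ for $l>-\chi(S)$. The next lemma is the argument of \cite{OR,BMM} in our setting.

\begin{lem}\label{heavy}
$\ind\mathcal H_l\le1$.
\end{lem}

\begin{proof}
Let $H_\sigma^\pm$ be the union of the $F^*$, taken over the pieces $F$ of $F_\sigma$ with $\chi(F)<0$ and sign $\pm$. These two sets are disjoint and have total area $2\pi l$. By \eqref{esssign}, they increase with $\sigma$. Within $\mathcal H_l$, they therefore agree up to null sets for comparable $\sigma$. The difference of their characteristic functions is an odd map to $L^1(S)\setminus\{0\}$ as required.
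\end{proof}

Let $\mathcal A$ be the set of the remaining simplices, those for which all pieces are discs, annuli, or cross caps. By \eqref{subadd} and Lemma \ref{heavy},
\begin{equation}\label{split}
 n\le\ind\mathcal A-\chi(S).
\end{equation}

A \emph{step} is a pair $\sigma<\tau$ in $\mathcal A$. We also allow $\sigma=\emptyset$, with $F_\emptyset=\emptyset$, and the steps of a chain $\sigma_1<\dots<\sigma_r$ are $\emptyset<\sigma_1$ and the $\sigma_{i-1}<\sigma_i$. In a step $\sigma<\tau$, a piece of $F_\tau$ is called
\begin{enumerate}
\item \emph{new} if it does not meet $F_\sigma$;
\item \emph{reversed} if it is a disc which contains exactly one piece of $F_\sigma$, and that piece has the opposite sign.
\end{enumerate}
In both cases we speak of a \emph{birth}.

\begin{lem}\label{births}
In the steps of a chain in $\mathcal A$, there are altogether at most $m$ births and at most $d$ new discs. The new discs are pairwise disjoint.
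\end{lem}

\begin{proof}
To each birth in a step $\sigma<\tau$ we assign a low elementary domain in $F_\tau\setminus F_\sigma$. For a new piece, we take its interior. Let $\hat C$ be reversed and $D$ the piece of $F_\sigma$ inside it. Then $D$ is a disc, and $\partial D$ misses $C$ because the signs are opposite. Since $C$ is connected and contains $\partial\hat C$, it misses $D$. Hence the open annulus $\Int\hat C\setminus D$ contains $\Int C$ and is low. The domains obtained in this way along a chain are pairwise disjoint.
\end{proof}

Let $\delta(\sigma)$ be the number of pieces of $F_\sigma$ which are discs. We call a step $\sigma<\tau$ \emph{neutral} if it has no births and $\delta(\sigma)=\delta(\tau)$.

\begin{lem}\label{neutral}
Let $\sigma<\tau$ be neutral.
\begin{enumerate}
\item Inclusion is a sign preserving bijection from the disc pieces of $F_\sigma$ to those of $F_\tau$. Each disc piece of $F_\tau$ meets $F_\sigma$ only in the corresponding disc.
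\item The strips over the essential pieces of $F_\sigma$ and of $F_\tau$ have the same set of axes. For each oriented axis, the leftmost strips over $F_\sigma$ and $F_\tau$ have the same sign.
\end{enumerate}
\end{lem}

\begin{proof}
Each disc piece of $F_\tau$ contains a piece of $F_\sigma$, and all pieces it contains are discs. As $\delta(\sigma)=\delta(\tau)$, it contains exactly one, and all disc pieces of $F_\sigma$ occur in this way. The signs agree since no piece is reversed. This proves 1).

It follows that each essential piece of $F_\tau$ contains an essential piece of $F_\sigma$. So each strip over $F_\tau$ contains a strip over $F_\sigma$. Conversely, by \eqref{esssign}, each strip over $F_\sigma$ lies in a strip over $F_\tau$ with the same axis and sign. Hence, for a given oriented axis, the leftmost strip over $F_\sigma$ lies in the leftmost strip over $F_\tau$.
\end{proof}

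We come to the main estimate.

\begin{prop}\label{key}
Let $\mathcal Q\subseteq\mathcal A$ be symmetric, and suppose that each chain in $\mathcal Q$ has at most $b$ new discs. Then $\ind\mathcal Q\le m+2b$.
\end{prop}

\begin{proof}
We may assume $\mathcal Q\ne\emptyset$, so that $m\ge1$. We will apply Lemma \ref{vanish} to $M=|\mathcal Q|/\pm$.

\emph{Heights.}
Let $h(\tau)=h(-\tau)\ge1$ be the largest number of non-neutral steps in a chain in $\mathcal Q$ which ends at $\tau$. If $\sigma<\tau$, then $h(\sigma)\le h(\tau)$, and in the case of equality the step is neutral.

Consider a step $\sigma<\tau$ with $u$ births, $v$ of which are new discs. A disc piece of $F_\tau$ which is not new contains a disc piece of $F_\sigma$, so $\delta(\tau)\le\delta(\sigma)+v$. Hence
\[
 u+v+\delta(\sigma)-\delta(\tau)\ge u\ge0,
\]
and the left side vanishes only if the step is neutral. Summing along a chain and using Lemma \ref{births}, we get
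\begin{equation}\label{height}
 h(\tau)\le m+b-\delta(\tau).
\end{equation}

\emph{The cover.}
For $x\in|\mathcal Q|$, let $c(x)$ be the chain of vertices at which $x$ has a positive barycentric coordinate. Then $c(x)\subseteq c(x')$ for all $x'$ near $x$. Let $U_i$ be the open symmetric set of all $x$ for which $c(x)$ has an element of height $i$, and let $\sigma_i(x)$ be the largest such element. For $x\in U_I$, let $\mathcal D_I(x)$ be the set of new discs of the chain $(\sigma_i(x))_{i\in I}$. It consists of at most $b$ disjoint discs. By induction along the chain, every disc piece of $F_{\sigma_i(x)}$, $i\in I$, contains a member of $\mathcal D_I(x)$.

Suppose that $c(x)\subseteq c(x')$, and abbreviate $\sigma_i=\sigma_i(x)$ and $\sigma_i'=\sigma_i(x')$. Either $\sigma_i=\sigma_i'$ or $\sigma_i<\sigma_i'$ is neutral. For a disc piece $D$ of $F_{\sigma_i}$, write $D'$ for the disc piece of $F_{\sigma_i'}$ which contains it. We claim that
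\begin{equation}\label{bij}
 D\mapsto D'\quad\text{is a bijection}\quad\mathcal D_I(x)\to\mathcal D_I(x').
\end{equation}
Let $l<i$ be consecutive in $I$. We must show that $D$ meets $F_{\sigma_l}$ if and only if $D'$ meets $F_{\sigma_l'}$. One implication is obvious. If $D'$ meets $F_{\sigma_l'}$, then it contains a disc piece of $F_{\sigma_l'}$ and hence one of $F_{\sigma_l}$. The latter lies in $D'\cap F_{\sigma_i}=D$. This proves \eqref{bij}.

\emph{The maps $p_I$.}
Let $\mathcal C_I(x)\subseteq\Conf(S)$ be the set of configurations which consist of exactly one interior point of each disc in $\mathcal D_I(x)$. It is open and contractible, it equals $\mathcal C_I(-x)$, and it depends only on the part of $c(x)$ with heights in $I$. By \eqref{bij}, it increases with $c(x)$.

For each chain $c$ with $h(c)=I$, form the product over $i\in I$ of the simplices spanned by $c\cap h^{-1}(i)$. These products are the cells of a cell complex $K_I$. Normalizing the barycentric coordinates of each height $i\in I$ separately defines a map $U_I\to K_I$. By induction over the cells, choose an even map $K_I\to\Conf(S)$ which sends each closed cell into the corresponding contractible set $\mathcal C_I$. The composition is an even continuous map
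\[
 p_I\colon U_I\to\Conf(S)\quad\text{with}\quad p_I(x)\in\mathcal C_I(x).
\]
The sets $U_I$ and the maps $p_I$ descend to $M$, where we keep their names. It remains to check the three conditions of Lemma \ref{vanish}, with $m+2b$ as the exponent.

\emph{Condition 1).}
Let $\gamma$ be an $I$-trivial loop and $\emptyset\ne J\subseteq I$. Then the strands of $p_I\circ\gamma$ are closed, and any subset of them forms a trivial braid. Select one strand in each disc of $\mathcal D_J(\gamma(0))$, and let $q$ be the resulting braid. We claim that $q(t)\in\mathcal C_J(\gamma(t))$ for all $t$.

Let $c(x)\subseteq c(x')$, let $B\in\mathcal D_I(x)$ be a piece of $F_{\sigma_l}$, and let $D\in\mathcal D_J(x)$ be a piece of $F_{\sigma_i}$. If $l>i$, then $B\cap D=B'\cap D'=\emptyset$, since $B$ and $B'$ are new. If $l\le i$, then $B$ lies in a single piece of $F_{\sigma_i}$ and $B'$ in a single piece of $F_{\sigma_i'}$. Since $D'\cap F_{\sigma_i}=D$, we have $B\subseteq D$ if and only if $B'\subseteq D'$. Thus the distribution of the strands among the discs of $\mathcal D_J(\gamma(t))$ is locally constant in $t$, which proves the claim.

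Both $q$ and $p_J\circ\gamma$ now run through the sets $\mathcal C_J(\gamma(t))$. These are open and contractible, and $\mathcal C_J(\gamma(t))\subseteq\mathcal C_J(\gamma(t'))$ for $t'$ near $t$. Hence the two loops are homotopic, as one sees interval by interval in a fine subdivision. So $\gamma$ is $J$-trivial.

\emph{Condition 2).}
Let $\gamma$ be a loop in $U_i$ with $w(\gamma)\ne0$. It lifts to a path $x(t)$ in $|\mathcal Q|$ with $x(1)=-x(0)$. Put $\sigma(t)=\sigma_i(x(t))$. For $t'$ near $t$, either $\sigma(t')=\sigma(t)$ or $\sigma(t)<\sigma(t')$ is neutral. In particular, $\delta(\sigma(t))$ is constant.

If it were zero, we could fix an oriented axis of a strip over $F_{\sigma(0)}$. By Lemma \ref{neutral}, the sign of the leftmost strip with this axis would be constant in $t$, contradicting $\sigma(1)=-\sigma(0)$. So there are disc pieces. Each contains one strand of $p_{\{i\}}\circ\gamma$, and the sign of the disc around a given strand is constant in $t$. Since all signs are reversed at $t=1$, no strand closes up. Hence $\gamma$ is not $\{i\}$-trivial.

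\emph{Condition 3).}
Let $x\in U_I$, let $G=(p_I)_*\pi_1(U_I,x)$, and put $i=\max I$ and $\tau=\sigma_i(x)$. The braids in $G$ have $j\le b$ strands, and $|I|\le i=h(\tau)$. If $\delta(\tau)\ge1$, then \eqref{height} and Lemma \ref{braid} give
\[
 |I|+\cd G\le(m+b-1)+(b+1)=m+2b.
\]
If $\delta(\tau)=0$, we have $|I|\le m+b$ and need to show that $\cd G\le j$. We may assume $j\ge1$. Along a loop $\gamma$ in $U_I$ at $x$, all pieces of $F_{\sigma_i(\gamma(t))}$ are essential, and the first strand stays in their interior. A lift of this strand to $\mathbb H^2$ lies at each time in a strip. The axis of that strip is locally constant in $t$, hence constant. For a pure braid, the deck transformation determined by the first strand therefore preserves this axis. The stabilizer of the axis is cyclic and does not depend on $\gamma$, and Lemma \ref{braid} gives $\cd G\le j$.
\end{proof}

The last lemma provides the gain in the odd case.

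\begin{lem}\label{odd}
Suppose that $m=d$ is odd. Let $\mathcal T$ be the set of last elements of chains in $\mathcal A$ with $m$ new discs. Then $\ind\mathcal T\le1$.
\end{lem}

\begin{proof}
Let $\sigma\in\mathcal T$, and let $\hat C_1,\dots,\hat C_m$ be the new discs of a chain ending at $\sigma$. Each $C_i$ lies in $X_\sigma^+$ or $X_\sigma^-$, according to its sign. No hole $H$ of $C_i$ is low. Otherwise we could replace $\Int\hat C_i$ by the disc $\Int H$ and the annulus $\Int\hat C_i\setminus H$, and obtain $m+1$ disjoint low elementary domains.

Let $a$ be the number of positive discs in this chain and $a'$ the corresponding number in a second such chain ending at $\sigma$. Let $\hat C$ be a positive new disc of the first chain and $\hat C'$ a negative one of the second. Then $C$ and $C'$ are disjoint. Being low, neither lies in a hole of the other, so $\hat C\cap\hat C'=\emptyset$ by Lemma \ref{fill}. Thus we have $a+(m-a')$ disjoint low discs, and $a\le a'$. By symmetry, $a=a'$.

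Hence $2a-m$ depends only on $\sigma$. It changes sign with $\sigma$, and it is non-zero since $m$ is odd. If $\sigma<\tau$ in $\mathcal T$, we may append $\tau$ to the chain. This creates no further new disc, by Lemma \ref{births}, so that $2a-m$ takes the same value at $\sigma$ and $\tau$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{count}]
By Lemma \ref{births}, Proposition \ref{key} applies to $\mathcal A$ with $b=d$. Together with \eqref{split}, this gives $n\le m+2d-\chi(S)$.

Now let $m=d$ be odd. A chain in $\mathcal A\setminus\mathcal T$ has at most $m-1$ new discs. By \eqref{subadd}, Proposition \ref{key}, and Lemma \ref{odd},
\[
 \ind\mathcal A\le m+2(m-1)+1=3m-1,
\]
and hence $n\le3m-1-\chi(S)$. Since $n\le N(\lambda)$ was arbitrary, the theorem follows.
\end{proof}

\end{document}
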